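\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\tr{\operatorname{tr}}
\renewcommand\div{\operatorname{div}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Per{\operatorname{Per}}
\newcommand\mc{\operatorname{H}}
\newcommand\D{\mathrm{D}}
\newcommand\n{\mathbf{n}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title[The Plateau problem for extremal surfaces]{The Plateau problem for extremal surfaces in spacetimes of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Plateau problem for codimension two surfaces with zero mean curvature vector in globally hyperbolic spacetimes that satisfy the null energy condition and natural barrier conditions. In every dimension the solution is a stationary integral varifold, spacelike almost everywhere, which attains Wall's maximin value, and this value is strongly subadditive. In five-dimensional spacetimes the solution is smooth, embedded, and spacelike up to the boundary. The main new tool is an integral estimate that keeps the surface from becoming null. It is derived from a first integral of the null geodesic flow.
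\end{abstract}

\maketitle

\section{Introduction}

Let $(N^{n+1},g)$, $n\ge3$, be a smooth globally hyperbolic spacetime that satisfies the null energy condition: $\Ric(\xi,\xi)\ge0$ for null $\xi$. Let $M_0$ be a smooth spacelike Cauchy hypersurface. By \cite{BS} we can write $N=\mathbb R\times M_0$ and $g=-\mathcal N^2dt^2+g_t$, where the level sets of $t$ are Cauchy and $M_0=\{t=0\}$. We denote the projection to $M_0$ by $\pi$, and the second fundamental form of a spacelike hypersurface with respect to its future normal by $p$. We write $J=J^+\cup J^-$ and $I=I^+\cup I^-$.

A spacelike submanifold $\Sigma^{n-1}\subset N$ is \emph{extremal} if its mean curvature vector vanishes. Equivalently, it solves the marginally outer trapped surface equation $\mc_\Sigma+\tr_\Sigma p=0$ in every initial data set that contains it, for both orientations. Eichmair \cite{E} solved the Plateau problem for that equation in a given initial data set, in all dimensions; see \cite{AM} for closed surfaces. His solution depends on the initial data set. The Plateau problem for extremal surfaces is the version that depends only on the spacetime. It is an elliptic system which degenerates when the tangent plane becomes null, and its solutions are saddle points of area with infinite index and coindex.

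The problem is basic in holography, where Hubeny, Rangamani, and Takayanagi \cite{HRT} proposed that the entropy of a boundary region is proportional to the least area of an extremal surface homologous to it. Wall \cite{Wall} proposed to find this surface by minimizing area in each slice and then maximizing over slices, and he derived the strong subadditivity of entropy from this description. As he points out, his arguments are not meant to be mathematically complete. We use the form of his construction in which the boundary of the slices is fixed \cite{MWW,GMW}. In \cite{GMW} the optimal slices and surfaces are assumed to be piecewise smooth and stable under deformation of the slice, and the removal of the smoothness assumption is listed as an important open issue. We make no such assumptions here.

Let $\Omega\subset M_0$ be a compact connected domain with smooth boundary $S\neq\emptyset$. Let $\mathcal D=N\setminus J(M_0\setminus\Omega)$ be its domain of dependence and $\mathcal D^\circ=N\setminus J(\overline{M_0\setminus\Omega})$. We assume:
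\begin{itemize}
\item[(H1)] $S$ is untrapped: $\mc_S>|\tr_Sp|$ for the normal pointing out of $\Omega$.
\item[(H2)] There are $t_-<0<t_+$ such that, at each point of $\mathcal D\cap\{t=t_\pm\}$, this level set satisfies $\pm\tr_Pp<0$ for all its tangent $(n-1)$-planes $P$.
\end{itemize}
Condition (H2) is vacuous if $\mathcal D$ is compact. Otherwise it provides barriers in the sense of \cite{EW}. Some such condition is needed, cf.\ \cite{FMW}.

A \emph{slice} is a smooth spacelike graph $M=\{t=\tau(x)\}$ over $\Omega$ with $\tau=0$ on $S$. Together with $M_0\setminus\Omega$ it forms an acausal hypersurface, so $M\setminus S\subset\mathcal D^\circ$. Slices are uniformly Lipschitz in compact sets, and their uniform limits are achronal. If $M$ is a slice or such a limit and $E\subset\Omega$ has finite perimeter, let $\Per_M(E)$ be the area of the lift to $M$ of the reduced boundary $\partial^*E\setminus S$. For measurable $A\subset S$ put
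\[
m(M,A)=\inf_E\Big(\Per_M(E)+\int_S|1_E-1_A|\Big),\qquad \mathcal S(A)=\sup_{\text{slices }M}m(M,A).
\]
Let $T$ be the future unit normal of the level sets of $t$. The \emph{tilt} of a spacelike plane is $w=(1+|T^\top|^2)^{1/2}$. It tends to infinity as the plane becomes null.

\begin{theorem}[Plateau problem for extremal surfaces]\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Let $A\subset S$ be a compact domain with smooth, possibly empty, boundary $\Gamma$. There are a uniform limit $M$ of slices and a set $E\subset\Omega$ of finite perimeter with trace $A$ on $S$ such that the lift $\Sigma\subset M$ of $\partial^*E\setminus S$ has the following properties.
\begin{enumerate}
\item[(a)] $|\Sigma|=m(M,A)=\mathcal S(A)$, and $\overline\Sigma\setminus\Gamma\subset\mathcal D^\circ$.
\item[(b)] $\Sigma$ is spacelike almost everywhere and extremal: $\int_\Sigma\div_\Sigma X=0$ for all smooth vector fields $X$ with compact support in $N\setminus S$. Locally in $N\setminus S$, its tilt is in $L^4$, and its generalized second fundamental form with respect to any Riemannian metric is in $L^2$.
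\item[(c)] $|\Sigma|\le|\Sigma'|$ for every smooth compact embedded achronal extremal $\Sigma'$ with boundary $\Gamma$ and interior in $\mathcal D^\circ$ such that $\pi(\Sigma')$ and $A$ together bound an open subset of $\Omega$.
\item[(d)] If $n+1\le5$, then $\overline\Sigma$ is a smooth compact embedded spacelike submanifold with boundary $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Strong subadditivity]\label{ssa}
Assume {\rm(H1)} and {\rm(H2)}. In every dimension, and for all measurable $A,B\subset S$,
\[
\mathcal S(A\cup B)+\mathcal S(A\cap B)\le\mathcal S(A)+\mathcal S(B).
\]
\end{theorem}

No symmetry, smallness, or genericity is assumed, and vacuum spacetimes with any cosmological constant are allowed. Part (d) includes the dimension of the $\mathrm{AdS}_5/\mathrm{CFT}_4$ correspondence. When $A$ is a union of components of $S$ the theorem produces closed extremal surfaces. We do not prove smoothness, even on an open set, when $n+1\ge6$, and we do not discuss the limit in which $S$ recedes to conformal infinity.

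We now describe the method. In \cite{SY81,AM,E}, marginally outer trapped surfaces are cross-sections of cylinders that arise as limits of graphs solving a regularization of Jang's equation $\mc(u)+\tr(p)(u)=0$. We make the slice a second unknown and require both terms to vanish, up to a regularization. The linearization of this system is cooperative. For extremal surfaces this consequence of the null energy condition was observed by Engelhardt and Fischetti \cite{EF}. It gives a stability inequality for our graphs.

The main difficulty is to control the tilt. For maximal hypersurfaces this is Bartnik's gradient estimate \cite{Ba}, but in codimension two the equation for $w$ contains a quadratic curvature term of the wrong sign. If $T$ were parallel, stability would absorb this term, as in the work of Schoen and Yau \cite{SY76} on harmonic functions on stable hypersurfaces. In general the errors caused by $T$ are as large as the good terms. We remove them by replacing the energy $-\la T,\xi\ra$ of a null vector with a comparable \emph{nonlinear} function of $\xi$ that is conserved along null geodesics. The reason this works is that such a function becomes the energy of a parallel vector field in every plane wave limit \cite{Pe}. The result is an $L^4$ bound for $w$ in all dimensions. An $L^4$ curvature bound modeled on \cite{SSY} follows from it. That bound is scale invariant on four-dimensional graphs, which explains the restriction in (d).

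In Sections \ref{sec:system} and \ref{sec:barrier} we set up the system and its boundary barriers. Section \ref{sec:tilt} contains the tilt estimate and the solution of the Dirichlet problem. The statements that hold in all dimensions are proved in Section \ref{sec:plateau}, and part (d) in Section \ref{sec:reg}.

\section{A system of Jang type}\label{sec:system}

Constants $c,C>0$ depend only on the spacetime, $\Omega$, $t_\pm$, and the boundary regions, unless indicated. Let $\bar N=N\times\mathbb R$, $\bar g=g+dz^2$, and $Z=\partial_z$. Let $\|\cdot\|$ be the norm of the Riemannian metric $\bar g+2T\otimes T$.

For a future causal vector $\xi=\xi^0T+\vec\xi$ of $N$ put $|\xi|^2=-g(\xi,\xi)$ and $\epsilon=\xi^0-\|\vec\xi\|$. Then $\xi-\epsilon T$ is null or zero, and $\epsilon\xi^0\le|\xi|^2$. Hence on each compact set
\begin{equation}\label{nec}
\Ric(\xi,\xi)\ge-C|\xi|^2 .
\end{equation}
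Let $F=(\tr p_{M_0})\circ\pi+\kappa t$, with $\kappa$ so large that on $[t_-,t_+]\times\Omega$
\begin{equation}\label{F}
\Ric(\xi,\xi)+|\xi|\,dF(\xi)\ge0\ \text{ for future causal }\xi,\qquad \pm F>0\ \text{ where }t=t_\pm .
\end{equation}

Let $M$ be a slice with future unit normal $\n$, and let $G\subset M\times\mathbb R$ be the graph of a function $u$. Let $\nu$ be its upward unit normal and $\phi=\la Z,\nu\ra=(1+|\nabla^Mu|^2)^{-1/2}$. A \emph{solution} is a smooth pair $(\tau,u)$ with $t_-\le\tau\le t_+$ such that
\begin{equation}\label{sys}
\div_M(\phi\nabla^Mu)=0,\qquad \tr_Gp_M=\phi F .
\end{equation}

We regard $G^n$ as a submanifold of codimension two in $\bar N$. The symbols $\nabla$, $\Delta$, and $\int$ refer to its induced metric. A \emph{null frame} is a pair $\ell_\pm=e^{\pm\psi}(\nu\pm\n)/\sqrt2$ with $\psi$ any function. With $e_i$ an orthonormal tangent frame we write
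\begin{align*}
&\nabla^\perp\ell_\pm=\pm s\,\ell_\pm, &&X_\pm=\la X,\ell_\pm\ra, &&\alpha_\pm=\mp T_\pm=\|\ell_\pm\|/\sqrt2,\\
&\chi_\pm=\la\bar\nabla\ell_\pm,\cdot\ra|_{TG}, &&\theta_\pm=\tr\chi_\pm, &&k_\pm=|\chi_\pm|,\quad q=\chi_+\cdot\chi_-,
\end{align*}
and $\mathcal R(X,Y)=\sum\la\bar R(X,e_i)e_i,Y\ra$, $\mathcal R_0=\mathcal R(\ell_+,\ell_-)$. Note that $\mathcal R(\ell_\pm,\ell_\pm)=\Ric(\ell_\pm,\ell_\pm)$. Quantities with subscript $\pm$ are proportional to $e^{\pm\psi}$. The derivative $\D=\nabla\mp s$ preserves this property, and $\D^2$ denotes its Laplacian. The system \eqref{sys} reads
\begin{equation}\label{sys2}
\theta_\pm=\pm FZ_\pm .
\end{equation}
The functions
\[
w=(2\alpha_+\alpha_-)^{1/2},\qquad \sigma=\sqrt2\,(\alpha_-k_++\alpha_+k_-)/w
\]
do not depend on the frame, and $w$ is the tilt of $G$. In the \emph{$Z$-frame} $\psi=0$ we have $Z_\pm=\phi/\sqrt2$. In the \emph{$T$-frame} $\alpha_+=\alpha_-$ we have $\sigma=k_++k_-$.

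We record some elementary estimates. A unit tangent vector is orthogonal to $\ell_\pm$, so it can be written as
\begin{equation}\label{split}
e=\mu\,\ell_\pm/\alpha_\pm+e',\qquad|\mu|\le w,\quad\|e'\|=1 .
\end{equation}
The frame $(e_i,\ell_\pm)$ arises from a frame adapted to $T$ by a Lorentz transformation $L$ with $\|L\|\le C(\alpha_++\alpha_-)$. The singular values of $L$ are $\|L\|^{\pm1},1,\dots,1$, so \emph{$L$ has the same norm on bivectors as on vectors}. In particular, the components of $\bar\nabla^i\bar R$ in the $T$-frame are $O(w^{i+2})$, and $\mathcal R_0=O(w^2)$.

Let $W=-\la T,\n\ra\ge1$. From $\la Z,T\ra=0$ we get $\phi^2(W^2-w^2)\le(1-\phi^2)w^2$. Also, $\phi W$ times the volume form of $G$ projects to the volume form of $g_\tau$ on $\Omega$. Thus
\begin{equation}\label{phiW}
\phi W\le w,\qquad\frac{Z_+}{\alpha_+}+\frac{Z_-}{\alpha_-}=\frac{2\phi W}{w^2}\le\frac2w,\qquad\int_G\phi W\le C .
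\end{equation}
The mean curvature vector $\vec H$ of $G$ is parallel to $\n$, with $\|\vec H\|\le C\phi W$. Hence $\Delta z=0$. Note that $|\nabla z|^2=1-\phi^2$.

\begin{lemma}\label{lin}
At a solution, the linearized Dirichlet problem for \eqref{sys} is invertible. In the $Z$-frame, with $a^2=\frac12|\chi_++\chi_-|^2$,
\begin{equation}\label{jac}
-\Delta\phi/\phi\ \ge\ a^2+|s|^2+F\,s\cdot\nabla z+\mathcal R_0-Cw .
\end{equation}
\end{lemma}

\begin{proof}
Vary $G$ along a normal field $X$, keeping $\ell_\pm$ parallel for the normal connection. Then $\bar\nabla_X\ell_\pm=-\D X_\pm$. By the usual formula for the variation of $\vec H$, the variation of $-\theta_\pm\pm FZ_\pm$ is
\begin{equation}\label{L}
(\mathcal LX)_\pm=\D^2X_\pm\mp F\,\D_{\nabla z}X_\pm+\big(q+\mathcal R_0\pm Z_\pm dF(\ell_\mp)\big)X_\pm+(k_\pm^2+r_\pm)X_\mp ,
\end{equation}
where $r_\pm=\Ric(\ell_\pm,\ell_\pm)\pm Z_\pm dF(\ell_\pm)$. The $N$-component $\xi$ of $\pm\ell_\pm$ is future causal with $|\xi|=Z_\pm$. So $r_\pm\ge0$ by \eqref{F}. Invariance under vertical translation gives $\mathcal LZ^\perp=0$. Averaging its two components in the $Z$-frame and using \eqref{phiW} yields \eqref{jac}.

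In coordinates the system takes the form
\begin{equation}\label{coord}
\gamma^{ij}\partial_i\partial_j(\tau,u)=\text{a smooth function of }(x,\tau,\partial\tau,\partial u),
\end{equation}
where $\gamma$ is the induced metric. So the linearized problem has index zero. Suppose that $\mathcal LX=0$, that $X=0$ on $\partial G$, and that $\mu=\max X_\pm/Z_\pm>0$, the maximum being taken over $G$ and both signs. Both components of $\mu Z^\perp-X$ are nonnegative. By \eqref{L} each is then a supersolution of a scalar equation, and it is positive on $\partial G$. One of them has a zero, which contradicts the strong maximum principle. The same applies to $-X$, so $X=0$.
\end{proof}

Since $a^2\ge q+k_+k_-\ge0$, we obtain
\begin{equation}\label{V}
-\Delta\phi/\phi\ \ge\ V:=q+k_+k_-+\mathcal R_0-Cw\ \ge\ -C'w^2 .
\end{equation}
Consequently, for $v>0$ smooth and $\eta$ Lipschitz with compact support in $G\setminus\partial G$,
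\begin{equation}\label{stab}
\int(\Delta v+Vv)\,v\,\eta^2\le\int v^2|\nabla\eta|^2 .
\end{equation}

\section{Boundary barriers}\label{sec:barrier}

Fix smooth compact domains $A_1\subset A_2\subset S$ with disjoint boundaries. For Theorem \ref{main} we take $A_1=A$ and $A_2=S$. Write $A_i=\{d_i\ge0\}$, where $0$ is a regular value of $d_i\in C^\infty(S)$. For $j\in[0,\infty)$ we prescribe on $S$
\[
u=\varphi_j:=\operatorname{arsinh}(jd_1)+\operatorname{arsinh}(jd_2).
\]
The graphs $B_j\subset S\times\mathbb R$ of these functions have uniformly bounded geometry and uniform tubular neighborhoods. Indeed, away from the $\partial A_i$ the derivatives of $\varphi_j$ are bounded. Near $\partial A_i$ the graph is $\{d_i=j^{-1}\sinh(z-\psi_j)\}$, where $\psi_j$ has bounded derivatives. From now on all solutions have one of these boundary values, and $c,C$ do not depend on $j$.

Near $S$ we use coordinates $(x,r,\hat t)$. Here $x\in S$, $r$ is signed distance to $S$ in $M_0$, positive in $\Omega$, and $\hat t$ is proper time along the geodesics normal to $M_0$.

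\begin{lemma}\label{wedge}
There are $c_0,r_0>0$ such that, at all points of a solution $G$ with $r\le r_0$,
\[
|\hat t|\le(1-c_0)\,r,\qquad\dist\big((x,z),B_j\big)\le Cr .
\]
In particular $w\le W\le C$ and $\phi\ge c(j)>0$ on $\partial G$.
\end{lemma}

\begin{proof}
Let $h$ be a smooth truncation of the signed distance to $B_j$ in $S\times\mathbb R$, with either sign and with uniformly bounded derivatives. For small $\epsilon>0$ and $\mu>0$, let $O_\mu\subset M_0\times\mathbb R$ be the closed exterior region $\{r\le\epsilon h-\mu\}$. We claim that $G\cap J(O_\mu)=\emptyset$.

This holds for $\mu>\epsilon\sup|h|$, because $G\subset\mathcal D\times\mathbb R$. If the claim fails, take the largest $\mu>0$ for which it does. Then $G$ meets neither $I(O_\mu)$ nor the interior of $O_\mu$. Some $y'\in G$ is joined to some $y\in\partial O_\mu$ by a null geodesic, possibly constant. We have $y'\notin\partial G$, since $\partial G\subset(M_0\times\mathbb R)\setminus O_\mu$. The geodesic is therefore normal to both submanifolds, leaves $\partial O_\mu$ inwards, and has no focal point of either in its interior. Let $\xi$ be its tangent, with $\|\xi\|=1$ at $y$. Its affine length is bounded, and $\la\xi,Z\ra=O(\epsilon)$ is constant.

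At an intermediate point, the null hypersurfaces generated by $\partial O_\mu$ and by $G$ touch from one side. Compare their expansions there and apply the Raychaudhuri equation on both parts of the geodesic. (If $y=y'$, compare at $y$.) By (H1) and \eqref{nec},
\[
\theta_\xi(G)\le\theta_\xi(\partial O_\mu)-\int\Ric(\xi,\xi)\le-c+C\epsilon .
\]
But $|\theta_\xi(G)|\le C\epsilon$ by \eqref{sys2}. This proves the claim for a fixed small $\epsilon$.

Thus $G$ misses $J(\{r<\epsilon|h|\})$. In particular $\epsilon|h|\le r$ on $G$. The causal shadow on $M_0\times\mathbb R$ of a point near $S\times\mathbb R$ contains a ball of radius $(1-C|\hat t|)|\hat t|$ about $(x,r,z)$. The distance from this center to $\{r<\epsilon|h|\}$ is at most $(1+Cr)(1+\epsilon^2)^{-1/2}r$. The lemma follows.
\end{proof}

Let $\mathcal C\subset\mathcal D$ be the closure of the union of the slices of all solutions. It is compact, and $\mathcal C\setminus S\subset\mathcal D^\circ$. Otherwise an achronal limit of these slices would contain a null segment ending on $S$, contrary to Lemma \ref{wedge}. Choose a compact set $\mathcal C'\subset\mathcal D^\circ\cup S$ that is a neighborhood of $\mathcal C\setminus S$ and equals $\{|\hat t|\le(1-c_0/2)r\}$ near $S$. Let $0<\varrho\le1$ be smooth on $\mathcal C'\setminus S$ and equal to $r$ near $S$.

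\begin{lemma}\label{conf}
{\rm(i)} If $y,y'\in(\mathcal C'\setminus S)\times\mathbb R$ are causally related, then $\varrho(y')\le C\varrho(y)$, and the $\|\cdot\|$-distance from $y$ to $y'$ is at most $C\varrho(y)$.

{\rm(ii)} There are bounded functions $f_0,f$ on $\mathcal C\setminus S$ such that, on every solution,
\[
\Delta f_0\ge w^2-C,\qquad\varrho^2\Delta f\ge w^2-C,\qquad\varrho|\nabla f|\le Cw .
\]
\end{lemma}

\begin{proof}
(i) The causal relation is closed. So if $y$ is close to $S\times\mathbb R$, then $y'$ is close to $y$. There, the functions $(1-c_0/4)r\pm\hat t$ are both comparable to $\varrho$, and they are monotone in opposite senses along causal curves. The distance is at most $C|t(y)-t(y')|$.

(ii) We have $|\nabla t|^2\ge c(w^2-1)$ and $|\Delta t|\le Cw^2$. So a multiple of $e^{\kappa t}$ with $\kappa$ large serves as $f_0$. For $f$ replace $t$ by $t'=\zeta(r)\hat t/r+\kappa't$, where $\zeta$ is a cutoff equal to $1$ near $S$ and $\kappa'$ is large. On $\mathcal C$ this function is bounded, $\varrho\,dt'$ is uniformly timelike and of norm comparable to $1$, and $\varrho^2\|\bar\nabla^2t'\|\le C$.
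\end{proof}

To \emph{normalize} at a point means to rescale the metric, and $\varrho$ with it, so that $\varrho=1$ there. This preserves all bounds on the ambient data.

\section{The tilt estimate and the Dirichlet problem}\label{sec:tilt}

We use two weights on $(\mathcal C'\setminus S)\times\mathbb R$:
\begin{equation}\label{weights}
\omega=1\qquad\text{or}\qquad\omega(y)=\varrho(y)^2\big(\varrho(y_0)^2+|y-y_0|^2\big)^{-n}.
\end{equation}
Here $y_0$ is any point, and $|y-y_0|$ is computed from $z$ and a fixed Euclidean embedding of $N$. In both cases $\|\bar\nabla^i\log\omega\|\le C\varrho^{-i}$ for $i=1,2$. Let $\zeta\ge0$ be smooth on $N\setminus S$, supported in $\mathcal C'$, and equal to $1$ on $\mathcal C\setminus S$, with $\|\bar\nabla^i\zeta\|\le C\varrho^{-i}$. For a future null vector $\xi$ of $\bar N$ define
\[
\mathfrak a(\xi)=\Big(\int\frac{\zeta}{\varrho\,\omega}(\exp\lambda\xi)\,d\lambda\Big)^{-1},
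\]
the integral being taken over the whole geodesic. This function is homogeneous of degree one and \emph{invariant under the geodesic flow}. By Lemma \ref{conf}(i), only $|\lambda|\le C\varrho/\|\xi\|$ contributes. So over $(\mathcal C\setminus S)\times\mathbb R$ it is comparable to $\omega\|\xi\|$, and after normalization $\log(\mathfrak a(\xi)/\|\xi\|)$ has two bounded derivatives in the base point and the direction. On $G\setminus\partial G$ put
\[
v=\big(2\,\mathfrak a(\ell_+)\,\mathfrak a(-\ell_-)\big)^{1/2},\qquad c\,\omega w\le v\le C\omega w .
\]

\begin{lemma}\label{key}
On every solution,
\begin{align}
\frac{\Delta w}w+V&\ge\frac{\sigma^2}{4n}-C\frac{w^2}{\varrho^2}, & |\nabla\log w|&\le\sigma+C\frac w\varrho,\label{keyw}\\
\frac{\Delta v}v+V&\ge\frac{\sigma^2}{2n}-\frac Cw\Big(\sigma^2+\frac{w^2}{\varrho^2}\Big), & |\nabla\log v|&\le C\Big(\sigma+\frac1\varrho\Big).\label{keyv}
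\end{align}
\end{lemma}

The point is the additional factor $1/w$ in the error terms of \eqref{keyv}.

\begin{proof}
Normalize at $y\in G$ and use the $T$-frame, in which $Z_\pm$ and $\theta_\pm$ are bounded by \eqref{phiW}. All formulas below hold at $y$.

\emph{Step 1.} Let $K$ be parallel along the geodesics of $\bar N$ through $y$, with $\|K\|\le C$. Then $\bar\nabla K=0$ and $\bar\nabla^2_{X,X}K=0$ at $y$. Hence $\D K_\pm=\chi_\pm(K^\top)$ and $\nabla K^\top=-K_-\chi_+-K_+\chi_-$. The Codazzi equation $\div\chi_\pm=\D\theta_\pm+\mathcal R(\cdot,\ell_\pm)$ gives
\begin{equation}\label{K}
\D^2K_\pm+(q+\mathcal R_0)K_\pm+\big(k_\pm^2+\Ric(\ell_\pm,\ell_\pm)\big)K_\mp=\D_{K^\top}\theta_\pm+\mathcal R(K,\ell_\pm).
\end{equation}
The right side is $O(w^2+w\sigma)$. For the first term this follows from \eqref{sys2} and $\D Z_\pm=\chi_\pm(\nabla z)$. For the second, \eqref{split} gives $\|K\wedge e_i\|\le Cw$ and $\|e_i\wedge\ell_\pm\|\le Cw$.

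Now take $K(y)=T$ and put $\bar w^2=-2K_+K_-$. Then $\D K_\pm/K_\pm=\mp\sqrt2\,\chi_\pm(e)$, where $e=T^\top/w$ has length less than $1$. So $|\nabla\log\bar w|\le\sigma$. Moreover,
\[
\frac{\Delta\bar w}{\bar w}=\frac12\sum_\pm\frac{\D^2K_\pm}{K_\pm}-\frac12\big|(\chi_++\chi_-)(e)\big|^2 .
\]
Since $\chi_++\chi_-$ has bounded trace, the last square is at most $\frac{n-1}n\sigma^2+C(1+\sigma)$. By \eqref{nec}, $\Ric(\ell_\pm,\ell_\pm)\ge-C$. The terms $q+\mathcal R_0$ in \eqref{K} and in $V$ cancel, and we obtain
\begin{equation}\label{wbar}
\Delta\bar w/\bar w+V\ge\sigma^2/(2n)-C(\sigma+w).
\end{equation}

\emph{Step 2.} Complete $K$ to an orthonormal frame $K,K^1,\dots,K^{n+1}$ of radially parallel fields. A future null vector is a multiple of $K+\sum\vartheta_aK^a$ with $\vartheta\in\mathbb S^n$. For the vector $\pm\ell_\pm$ we have
\[
\vartheta_a-\vartheta_a(y)=-K'_\pm/K_\pm,\qquad K'=K^a+\vartheta_a(y)K .
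\]
At $y$ we have $K'_\pm=0$. Hence $|K'^\top|\le C$ by \eqref{split}, and $|K'_\mp|=|\la K',\ell_++\ell_-\ra|\le C$. Applying \eqref{K} to $K'$ gives
\begin{equation}\label{dir}
|\nabla\vartheta|\le C\sigma/w,\qquad|\Delta\vartheta|\le C(\sigma^2+w^2)/w .
\end{equation}

\emph{Step 3.} Write $\mathfrak a(\xi)=-\la K,\xi\ra\,e^{h(x,\vartheta)}$, where $x$ denotes normal coordinates of $\bar N$ at $y$. The first two derivatives of $h$ are bounded. Let $h_\pm$ be the function on $G$ obtained by inserting $\xi=\pm\ell_\pm$, so that $v=\bar w\,e^{(h_++h_-)/2}$.

Along a null geodesic through $y$, the quantities $\mathfrak a$, $\la K,\xi\ra$, and $\vartheta$ are all constant. Therefore $\partial_xh(\ell_\pm)=0$ and $\partial_x^2h(\ell_\pm,\ell_\pm)=0$, where $h$ is evaluated in the direction of $\pm\ell_\pm$. By \eqref{split}, $\partial_xh(e_i)=O(1)$ and $\partial_x^2h(e_i,e_i)=O(w)$. The chain rule, \eqref{dir}, and $\|\vec H\|\le Cw$ give
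\[
|\nabla h_\pm|\le C(1+\sigma/w),\qquad|\Delta h_\pm|\le C(w+\sigma^2/w).
\]
With \eqref{wbar} this proves \eqref{keyv}.

If we use $-\la T,\xi\ra$ in place of $\mathfrak a$, then $h(0,\vartheta)\equiv0$. In this case $|\nabla h_\pm|\le Cw$ and $|\Delta h_\pm|\le C(w^2+\sigma)$, which proves \eqref{keyw}.
\end{proof}

Put $U=w^2+w\sigma$. The last part of the proof and \eqref{K} also show that, after normalization and in any null frame,
\begin{equation}\label{alpha}
|\D\alpha_\pm|\le Cw\,(k_\pm+\alpha_\pm),\qquad|\D^2\alpha_\pm|\le CU\,(k_\pm+\alpha_\pm).
\end{equation}

\begin{theorem}[Tilt estimate]\label{tilt}
For both weights in \eqref{weights}, and all Lipschitz $\eta$ with compact support in $G\setminus\partial G$,
\[
\int\omega^2w^2\Big(\sigma^2+\frac{w^2}{\varrho^2}\Big)\eta^2\le C\int\omega^2\Big(w^2|\nabla\eta|^2+\frac{\eta^2}{\varrho^2}\Big).
\]
\end{theorem}

\begin{proof}
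Let $\mathcal E=\int\omega^2w^2|\nabla\eta|^2$. By \eqref{stab} and \eqref{keyv},
\[
\int\omega^2w^2\sigma^2\eta^2\le C\mathcal E+C\int\omega^2\big(w\sigma^2+w^3\varrho^{-2}\big)\eta^2 .
\]
For a fixed $\beta\in(\frac12,1)$ close to $1$, \eqref{keyw} and $V\ge-Cw^2$ give $\Delta w^\beta+Vw^\beta\ge w^\beta(c\sigma^2-Cw^2\varrho^{-2})$. Apply \eqref{stab} to $w^\beta$ with cutoff $\omega\eta$:
\[
\int\omega^2w\sigma^2\eta^2\le C\mathcal E+C\int\omega^2w^{2+2\beta}\varrho^{-2}\eta^2 .
\]
Finally, multiply $\Delta f\ge(w^2-C)\varrho^{-2}$ by $v^2\eta^2$ and integrate by parts. The gradient bound in \eqref{keyv} and the Cauchy--Schwarz inequality give
\[
\int\omega^2w^4\varrho^{-2}\eta^2\le C\mathcal E+C\int\omega^2w^2(\sigma^2+\varrho^{-2})\eta^2 .
\]
Combine the three inequalities. Since $2+2\beta<4$, Young's inequality finishes the proof.
\end{proof}

\begin{corollary}\label{L4}
Normalize at $y_0\in G\setminus\partial G$, and let $\mathcal W_R=\{\varrho\ge1/R,\ |y-y_0|\le R\}$. Then $\int_{G\cap\mathcal W_R}U^2\le C(R)$.
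\end{corollary}

\begin{proof}
The minimal graph $G$ is calibrated in $M\times\mathbb R$. Areas in $M\times\mathbb R$ are at most $C$ times the areas of their projections to $\Omega\times\mathbb R$. So the part of $G$ over a ball of radius $\rho$ has volume at most $C\rho^n$. For the second weight in \eqref{weights}, a dyadic sum then gives $\int\omega^2\varrho^{-2}\le C\omega(y_0)^2$. Since $\omega=O(\varrho^2)$ at $\partial G$, we may let $\eta\to1$ in Theorem \ref{tilt}.
\end{proof}

\begin{theorem}[Dirichlet problem]\label{dirichlet}
For every $j\ge0$ there is a solution $(\tau_j,u_j)$ with $u_j=\varphi_j$ on $S$.
\end{theorem}

\begin{proof}
For $j=0$ take $\tau=u=0$. Every solution has $t_-<\tau<t_+$. Indeed, where $\tau=t_+$, the form $p_M$ is bounded above by the form $p$ of the level set. Its trace over $TG$ is a convex combination of traces over $(n-1)$-planes, hence negative by (H2), whereas $\phi F>0$. The case $\tau=t_-$ is symmetric. So the set of admissible $j$ is open by Lemma \ref{lin}. To see that it is closed we derive estimates for $j$ in a bounded range. Constants may now depend on this range.

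\emph{First derivatives.} By \eqref{V} and Lemma \ref{conf}, $\Delta(-\log\phi+Cf_0)\ge-C_1$. Since $\Delta z^2=2(1-\phi^2)$, we have $\phi^2\ge\frac12$ at an interior maximum of $-\log\phi+Cf_0+C_1z^2$. The harmonic function $z$ is bounded by its boundary values. With Lemma \ref{wedge} we get $\phi\ge c$.

Next take $\omega=1$. At an interior maximum of $\log(v/\phi)+\delta f$ we have $\nabla\log\phi=\nabla\log v+\delta\nabla f$. After normalization, \eqref{V} and \eqref{keyv} give
\[
0\ge\Big(\frac1{2n}-\frac Cw\Big)\sigma^2-Cw-C\delta(\sigma+1)w+\delta(w^2-C).
\]
For a fixed small $\delta$ this bounds $w$ at that point. Since $w\le C$ on $\partial G$, it follows that $w\le C$ everywhere, and $W\le w/\phi\le C$. Thus the slices are uniformly spacelike, the gradients are bounded, and \eqref{coord} is uniformly elliptic.

\emph{Second derivatives.} We claim that $|\partial^2(\tau,u)|\le C/\varrho$. Otherwise, rescaling at a maximum of $\varrho|\partial^2(\tau,u)|$ produces an entire solution $\mathbf u=(\tau,u)$ in Minkowski space, with $F=0$ and the same first derivative bounds, that is not affine. For it, \eqref{V} and \eqref{wbar} hold without error terms. So the bounded function $w/\phi$ satisfies $\div(\phi^2\nabla(w/\phi))\ge c|\partial^2\mathbf u|^2$. The Green function of this operator is comparable to $|x|^{2-n}$ \cite{LSW}. Hence $\int|\partial^2\mathbf u|^2|x|^{2-n}<\infty$, and $R^{2-n}\int_{B_R}|\partial^2\mathbf u|^2\to0$. By the Poincar\'e inequality and the Lipschitz bound, $\mathbf u$ is within $o(R)$ of an affine map on $B_R$.

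On the other hand, $\mathbf u$ and all affine functions are harmonic on $G$. If $|\mathbf u-\mathbf l|\le\epsilon R$ on $B_R$ with $\mathbf l$ affine, then Caccioppoli's inequality shows that the metric of $G$ is $C\epsilon$-close to a constant one in mean square on $B_{R/2}$. For small $\epsilon$, De Giorgi's estimate and compactness show that $(\mathbf u-\mathbf l)/(\epsilon R)$ is uniformly close on $B_{R/4}$ to a solution of a constant coefficient equation. So $\mathbf u$ is within $\epsilon\theta R$ of an affine map on $B_{\theta R}$, for a fixed $\theta\in(0,1)$. Iterating from arbitrarily large $R$ shows that $\mathbf u$ is affine, a contradiction.

\emph{The boundary.} Krylov's estimate \cite[Theorem 9.31]{GT} applies to each component of \eqref{coord}. At each boundary point it gives an affine approximation with error $O(\dist^{1+\beta})$ for some $\beta>0$. Interpolation with the bound $C/\varrho$ for second derivatives gives a global H\"older bound for the gradient. Schauder theory gives the remaining estimates.
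\end{proof}

\section{The Plateau problem in arbitrary dimension}\label{sec:plateau}

Let $M_j$ and $G_j$ be the slices and graphs from Theorem \ref{dirichlet}. The first inequality below applies Wall's construction of a representative \cite{Wall} to the smooth graph $G_j$, rather than to the unknown optimal surface.

\begin{lemma}\label{rep}
For each slice $M'$ there is a constant $C'$ such that, for all $j$ and $z_1<z_2$,
\begin{align}
\int_{z_1}^{z_2}m(M',\{\varphi_j>z\})\,dz&\le\big|G_j\cap\{z_1-C'<z<z_2+C'\}\big|+C',\label{rep1}\\
\big|G_j\cap\{z_1<z<z_2\}\big|&\le\int_{z_1}^{z_2}m(M_j,\{\varphi_j>z\})\,dz+\int_{G_j\cap\{z_1<z<z_2\}}\phi^2 .\label{rep2}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $j$. Let $\tilde E$ be the set of $(x,z)\in\Omega\times\mathbb R$ with $z<u(x)$ whose lift to $M'\times\mathbb R$ is not in the closed set $J(G)$. Points of $(S\times\mathbb R)\setminus\partial G$ are not in $J(G)$. So $\tilde E$ agrees with the subgraph of $u$ near them, and its trace is $\{z<\varphi\}$.

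Let $y'\notin G$ be the lift of a boundary point of $\tilde E$ over the interior of $\Omega$. Then $y'\in J(G)\setminus I(G)$. So $y'$ lies on a null geodesic normal to $G$ at an interior point $y$, with no focal point before $y'$. The geodesic stays in $\mathcal D^\circ\times\mathbb R$. After leaving $y$ its projection does not meet the graph of $u$, because $G$ is acausal and $y'\notin I(G)$. Hence it starts into the subgraph, in the direction $-\ell_+$ or $-\ell_-$. One of these is past directed and the other future directed, so only one can reach $M'\times\mathbb R$.

Scale the initial tangent to have norm $1$. The affine length and the change in $z$ are then bounded. By \eqref{phiW} the $z$-component of the tangent is $O(\phi W/w^2)$. By \eqref{sys2}, \eqref{nec}, and the Raychaudhuri equation, the expansion stays below $C'\phi W/w^2$. So the map $y\mapsto y'$ has Jacobian at most $1+C'\phi W$. The area formula and $\int_G\phi W\le C$ bound the perimeter of $\tilde E$ in $M'\times(z_1,z_2)$ by the right side of \eqref{rep1}. Slicing by $z$ proves \eqref{rep1}.

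The field $X=\phi\nabla^Mu$ is divergence free on $M$, and $|X|=|\nabla z|\le1$. For almost every $z$, the integral of $|X|$ over $\{u=z\}$ equals the outward flux of $X$ through $\{\varphi>z\}\subset S$. By the divergence theorem this flux is at most $m(M,\{\varphi>z\})$. Now \eqref{rep2} follows from $1=|\nabla z|^2+\phi^2$ and the coarea formula.
\end{proof}

Let $I_{1,j}=[\frac12\log j,\frac32\log j]$ and $I_{2,j}=-I_{1,j}$. For $z$ within bounded distance of $I_{i,j}$, the set $\{\varphi_j>z\}$ agrees with $A_i$ outside an $o(1)$-neighborhood of $\partial A_i$ as $j\to\infty$. From the definition,
\begin{equation}\label{cont}
|m(M,A)-m(M,A')|\le|A\,\triangle\,A'| .
\end{equation}
Apply Lemma \ref{rep} on $I_{i,j}$ and divide by its length. Since $\int\phi^2\le C$, this gives $m(M',A_i)\le m(M_j,A_i)+o(1)$ for each slice $M'$. Therefore
\begin{equation}\label{both}
m(M_j,A_i)\to\mathcal S(A_i)\qquad\text{for both } i=1,2 .
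\end{equation}

\begin{proof}[Proof of Theorem \ref{ssa}]
Perimeter is submodular, and hence so is $m(M,\cdot)$ for each slice, as in \cite{HT}. Given $\epsilon>0$, choose $A_1\subset A_2$ as in Section \ref{sec:barrier} within $\epsilon$ in measure of $A\cap B$ and $A\cup B$. By \eqref{cont},
\[
m(M_j,A_1)+m(M_j,A_2)\le m(M_j,A)+m(M_j,B)+2\epsilon\le\mathcal S(A)+\mathcal S(B)+2\epsilon .
\]
Use \eqref{both} and \eqref{cont}, and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)--(c)}]
By \eqref{phiW} there are $z_j\in I_{1,j}$ such that $\int_{G_j\cap\{|z-z_j|<R\}}\phi W\to0$ for every $R$. Translate so that $z_j=0$. Along a subsequence, $M_j\to M$ uniformly.

The $\|\cdot\|$-volume element of $G_j$ is comparable to $w$ times the induced one. In the $T$-frame, the covectors dual to $\ell_++\ell_-$ and $(\ell_+-\ell_-)/w$ form a $\|\cdot\|$-orthogonal basis of the conormal space, with lengths comparable to $1$. So the $\|\cdot\|$-second fundamental form is $O(1+\sigma)$. By Corollary \ref{L4}, the $G_j$ have locally bounded mass and $L^2$ curvature in $(N\setminus S)\times\mathbb R$. By \cite{Al,Hu}, a subsequence converges to an integral varifold $\mathbf V$ with curvature in $L^2_{\rm loc}$, supported in $M\times\mathbb R$.

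The bound on $\int w^4$ passes to the limit by lower semicontinuity. In particular, almost every tangent plane of $\mathbf V$ is spacelike. The same bound makes $\div_{G_j}X=O(w^2)$ uniformly integrable. Since $\int\|\vec H\|\le C\int\phi W\to0$ locally, $\mathbf V$ is stationary for the Lorentzian area. Let $\mu$ be its Lorentzian area measure, counted with multiplicity. By \eqref{rep2} and \eqref{both},
\begin{equation}\label{chain1}
\mu(\{|z|<R\})\le2R\,\mathcal S(A).
\end{equation}

The sets $\{|u_j|<R\}\subset\Omega$ have measure tending to zero. So the subgraphs of the $u_j$ subconverge to a cylinder $E\times\mathbb R$ of locally finite perimeter away from $S\times\mathbb R$. By Lemma \ref{wedge}, near $S$ the boundary of $E$ lies in $\{\dist(x,\Gamma)\le Cr\}$, and $E$ has trace $A$. The part of this region where $r$ is comparable to $2^{-i}$ is covered by $C2^{i(n-2)}$ balls of radius $c2^{-i}$. By Corollary \ref{L4}, each carries perimeter at most $C2^{-i(n-1)}$. So $E$ has finite perimeter. The lift $\Sigma\times\mathbb R$ of the reduced boundary is contained in $\mathbf V$ up to a null set. Hence
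\begin{equation}\label{chain2}
2R\,\Per_M(E)\le\mu(\{|z|<R\}).
\end{equation}

For a fixed set $E'$ of finite perimeter, the integrand $(1-\mathcal N^2|\nabla^{\partial^*E'}\tau|^2)^{1/2}$ of $\Per_M(E')$ is concave in the tangential gradient of $\tau$. These gradients converge weakly on each $C^1$ piece of $\partial^*E'$. Thus $\limsup\Per_{M_j}(E')\le\Per_M(E')$, and \eqref{both} gives
\begin{equation}\label{chain3}
\mathcal S(A)\le m(M,A)\le\Per_M(E).
\end{equation}
So equality holds in \eqref{chain1}--\eqref{chain3}. Since $\mu$ has the same null sets as the weight of $\mathbf V$, we conclude that $\mathbf V$ is $\Sigma\times\mathbb R$ with multiplicity one. Together with $M\subset\mathcal C$, this proves (a) and (b).

For (c), repeat the proof of \eqref{rep1} in $N$, with $\Sigma'$ in place of $G$ and the region it bounds in place of the subgraph. Take $y$ to be the last point of $\Sigma'$ on the null geodesic. The initial expansion is zero, so the Jacobian is at most $1$. This gives $m(M',A)\le|\Sigma'|$ for every slice $M'$.
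\end{proof}

\section{Regularity}\label{sec:reg}

\subsection*{The integral curvature estimate}
The $Z$-frame may be arbitrarily boosted relative to $T$, so the ambient curvature is not controlled in it. For this reason we truncate the curvature. After normalization, and in the $Z$-frame, put
\[
b^2=\tfrac12|\chi_+-\chi_-|^2=a^2-2q,\qquad \tilde k_\pm=\frac{k_\pm^3}{(k_\pm+\alpha_\pm)^2},\qquad P^2=\tilde k_+^2+\tilde k_-^2+U .
\]
If $k_+\le\alpha_+$ or $k_-\le\alpha_-$, then $k_+k_-\le w\sigma$. Otherwise $\tilde k_\pm\ge k_\pm/4$. So
\begin{equation}\label{kk}
k_+k_-\le16\,\tilde k_+\tilde k_-+U\le CP^2 .
\end{equation}

\begin{lemma}\label{ssy}
In the setting of Corollary \ref{L4}, $\int_{G\cap\mathcal W_R}P^4\le C(R)$. If $\eta$ is Lipschitz and supported in $\mathcal W_R$, and $-\Delta\eta^2\le\Theta$ weakly for a function $\Theta\ge0$, then
\begin{equation}\label{cacc}
\int P^4\eta^2\le C(R)\int\Big(P^2\big(|\nabla\eta|^2+\Theta\big)+\eta^2\Big).
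\end{equation}
\end{lemma}

\begin{proof}
Fix a sign and omit it from $\chi,k,\alpha,\tilde k$. For an extremal submanifold of flat space, Simons' identity reads
\[
\D^2\chi_\pm=-q\chi_\pm-k_\pm^2\chi_\mp-[\chi_\pm,[\chi_\mp,\chi_\pm]],
\]
and the last term is orthogonal to $\chi_\pm$. We estimate the additional terms of the general identity in the $T$-frame. The Codazzi defect is $O(w\alpha)$ and its derivative is $O(U\alpha)$. The ambient parts of the Gauss and Ricci equations are $O(w^2)$. The cubic terms containing $\theta_+$ or $\theta_-$ are $O(\sigma k)$. By \eqref{sys2}, the Hessian of $\theta_\pm$ is $\pm F\,\D_{\nabla z}\chi+O(U(k+\alpha))$. Hence, in any frame,
\begin{equation}\label{simons}
k\,\D^2k\ge|\D\chi|^2-|\D k|^2-2qk^2-Ck|\D k|-CUk(k+\alpha).
\end{equation}
The tensor $\D\chi$ is totally symmetric and trace free up to $O(w(k+\alpha))$. The refined Kato inequality of \cite{SSY}, whose constant is $1+\frac2n$, therefore gives
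\[
k\,\D^2k\ge c|\D k|^2-2qk^2-CU(k+\alpha)^2 .
\]
The function $\tilde k$ of $(k,\alpha)$ is convex and homogeneous of degree one. It satisfies $\tilde k/k\le\partial_k\tilde k\le3\tilde k/k$ and $|\partial_\alpha\tilde k|=2\tilde k/(k+\alpha)$. Using \eqref{alpha} and $|q|\alpha\le Uk$, we obtain
\begin{equation}\label{trunc}
\tilde k\,\D^2\tilde k\ge c|\D\tilde k|^2-2q\tilde k^2-CUk\tilde k .
\end{equation}

Now use the $Z$-frame, and put $\beta=\beta_\pm=\nabla\log\phi\mp s$. Since $\nabla\tilde k=\D\tilde k\pm s\tilde k$,
\[
Y:=\tilde k\,\D\tilde k-\tilde k^2\nabla\log\phi=2\tilde k\,\D\tilde k-\tilde k^2\beta-\tfrac12\nabla\tilde k^2 .
\]
From the first expression for $Y$ and \eqref{jac},
\[
\div Y\ge|\D\tilde k-\tilde k\beta|^2+\tilde k\,\D^2\tilde k+(a^2-Cw^2)\tilde k^2+F\tilde k^2s\cdot\nabla z .
\]
Because $\Delta z=0$, the last term is $\pm\frac12\div(F\tilde k^2\nabla z)+O(w\tilde k^2+\tilde k|\D\tilde k|)$. Insert \eqref{trunc}, multiply by $\eta^2$, and integrate by parts using the second expression for $Y$. This gives
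\begin{equation}\label{good}
\sum_\pm\int\big(|\D\tilde k|^2+\tilde k^2|\beta|^2+b^2\tilde k^2\big)\eta^2\le C\mathcal E,\qquad \mathcal E=\sum_\pm\int\tilde k^2\big(|\nabla\eta|^2+\Theta\big)+Uk\tilde k\eta^2 .
\end{equation}

Let $\tilde k_0=\min(\tilde k_+,\tilde k_-)$. Since $2s=\beta_--\beta_+$, we have $|\nabla\tilde k_0|\le\sum_\pm(|\D\tilde k|+\tilde k|\beta|)$. By \eqref{jac}, the operator $-\Delta-a^2+Cw^2$ is nonnegative. Testing it with $\tilde k_0\eta$ and using \eqref{good} gives $\int a^2\tilde k_0^2\eta^2\le C\mathcal E$. Also,
\[
k_\pm\tilde k_\pm\le\sqrt2\,b\,\tilde k_\pm+k_+k_-,\qquad\tilde k_+\tilde k_-\le(a+b)\,\tilde k_0 .
\]
With \eqref{kk} we get $\sum_\pm\int k^2\tilde k^2\eta^2\le C\mathcal E+C\int U^2\eta^2$. The terms $Uk\tilde k$ in $\mathcal E$ can now be absorbed. Since $\tilde k\le k$,
\[
\sum_\pm\int\tilde k^4\eta^2\le C\sum_\pm\int\tilde k^2\big(|\nabla\eta|^2+\Theta\big)+C\int U^2\eta^2 .
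\]
Theorem \ref{tilt} with $\omega=1$ now yields \eqref{cacc}. If $\eta$ is the square of an ambient cutoff function, then $|\nabla\eta|^2+|\Delta\eta^2|\le Cw^2\eta$. In this case the last display and Corollary \ref{L4} give the first assertion.
\end{proof}

\subsection*{The pointwise estimate}
Consider the frame independent function
\[
\Lambda^2=(\alpha_++\varrho k_+)(\alpha_-+\varrho k_-)=\tfrac12w^2+\tfrac1{\sqrt2}\varrho w\sigma+\varrho^2k_+k_- .
\]
A bound for $\Lambda$ controls only products. The positive Jacobi field lets us bound the factors as well.

\begin{lemma}\label{local}
Let $\lambda=\max_G\Lambda$. Normalize at $y\in G\setminus\partial G$, and multiply the induced metric of $G$ by $\lambda^2$. Then the injectivity radius at $y$ is at least $c$. On the ball $B_c(y)$, the metric and the inclusion into the normalized $\bar N$ are bounded in every $C^i$, and $\Lambda^2/\lambda^2$ has Lipschitz constant at most $C$.
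\end{lemma}

\begin{proof}
Since $w\le\sqrt2\lambda$, we have $\frac12\le\varrho\le2$ on a ball of fixed radius. In this proof $\alpha_\pm$ and $k_\pm$ are divided by $\lambda$, so that
\begin{equation}\label{prod}
(\alpha_++k_+)(\alpha_-+k_-)\le C .
\end{equation}
By the Gauss and Ricci equations, the curvature of $G$ and the form $ds$ are bounded. Pull everything back by $\exp_y$ to a ball of fixed radius in $T_yG$. Choose a null frame that is parallel along rays. Then the metric is uniformly elliptic and $|s|\le C$. So $\D^2$ is a divergence form operator with bounded coefficients, to which \cite[Theorems 8.17 and 8.18]{GT} apply.

Fix a small radius $\rho$. By \eqref{L},
\[
\D^2Z_\pm+k_\pm^2Z_\mp\le C\big(|\D Z_\pm|+Z_\pm\big).
\]
After a constant boost of the frame we have $\inf_{B_\rho}Z_+=\inf_{B_\rho}Z_-=:\iota$. The weak Harnack inequality bounds the local $L^1$ norms of $Z_\pm$ by $C(\rho)\iota$. With Caccioppoli's inequality it bounds those of $\nabla Z_\pm$ too. Integrating against a cutoff therefore gives $\int_{B_\rho}k_\pm^2\le C(\rho)$.

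By \eqref{alpha} and \eqref{simons}, $k_\pm+\alpha_\pm$ is a subsolution of an equation of the same type, and $|\nabla\alpha_\pm|\le C(k_\pm+\alpha_\pm)$. Let $\bar\alpha_\pm$ be the root mean square of $\alpha_\pm$ on $B_\rho$. Then
\[
\sup_{B_{\rho/2}}(k_\pm+\alpha_\pm)\le C\big(\bar\alpha_\pm+C(\rho)\big),
\]
where the outer constant is independent of $\rho$. By the Poincar\'e inequality and the gradient bound, $|\alpha_\pm-\bar\alpha_\pm|\le C\rho(\bar\alpha_\pm+C(\rho))$ on $B_{\rho/2}$.

If both $\bar\alpha_\pm\le C(\rho)$, then $\alpha_\pm$ and $k_\pm$ are bounded on $B_{\rho/2}$. Suppose instead that $\bar\alpha_+>C(\rho)$, say. As $\rho$ is small, $\alpha_++k_+$ is comparable to $\bar\alpha_+$ on $B_{\rho/2}$. So $\alpha_-+k_-\le C/\bar\alpha_+$ there by \eqref{prod}, and a constant boost again makes all four functions bounded. In either case we have a null frame with bounded $\alpha_\pm$, $k_\pm$, and $s$.

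The Lorentz transformation $L$ of this frame at $y$ has norm at most $C\lambda$ on vectors and on bivectors. Take normal coordinates $x$ of $\bar N$ at $y$, adapted to $T$. Integrating Cartan's structure equations along rays gives the classical form
\[
\bar g=\bar g_0+Q_x(x\wedge dx,\,x\wedge dx),
\]
where $\bar g_0$ is flat and $Q_x$ is a smooth family of bilinear forms on bivectors. The substitution $x=Lx'/\lambda$ gives
\[
\lambda^2\bar g=\bar g_0+\lambda^{-2}Q_{Lx'/\lambda}\big(L(x'\wedge dx'),\,L(x'\wedge dx')\big).
\]
On a fixed ball this metric is close to $\bar g_0$ and bounded in every $C^i$. The function $F$ and the components of the vector fields that define the rescaled $\alpha_\pm$ and $\theta_\pm$ obey such bounds too, because $\|L^{-1}\|\le C\lambda$.

Our frame has bounded derivative along geodesics of $G$. So in the coordinates $x'$ a ball of fixed radius in $T_yG$ is mapped injectively onto a graph with bounded $C^2$ norm. Schauder estimates for \eqref{sys2} give the assertions.
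\end{proof}

\begin{theorem}\label{point}
If $n\le4$, then $\Lambda\le C$ on every solution.
\end{theorem}

\begin{proof}
Suppose that $\lambda_i=\max\Lambda\to\infty$ along a sequence of solutions. By Lemma \ref{wedge} the maximum is attained at an interior point $y_i$. Normalize there. By Lemma \ref{local} and \eqref{kk}, the integral of $P^4$ over the intrinsic ball of radius $c/\lambda_i$ is at least $c\lambda_i^{4-n}$. For $n=3$ this contradicts Lemma \ref{ssy}.

Let $n=4$. Multiply the induced metric by $\lambda_i^2$ and divide $P$ by $\lambda_i$. This leaves $\int P^4$ unchanged. Let $B_R$ denote intrinsic balls about $y_i$.

\emph{Step 1: there is $R_0$ such that, for each $R$, we have $B_R\subset\mathcal W_{R_0}$ for large $i$ along a subsequence.} The functions $\varrho$ are uniformly Lipschitz. Consider the largest ball on whose smaller concentric balls $\varrho$ stays bounded below. On it, Lemma \ref{local} gives a smooth limit $\Phi$ of the projections to $N$. Its target is a rescaling of $N$, or Minkowski space. Since $\lambda_i^{-2}\|\vec H\|\to0$, the map $\Phi$ is harmonic. The pullback of $g$ is nonnegative and at most $\lambda_i^{-2}$ times the metric, so $\Phi^*g=0$.

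Thus $d\Phi$ has rank at most one, with null image. We follow Sampson \cite{Sa}. Near a point where $d\Phi\ne0$, write $\Phi=\mathbf c\circ\psi$ with $\mathbf c$ a null curve. Then $\mathbf c'\Delta\psi+|\nabla\psi|^2\nabla_{\mathbf c'}\mathbf c'=0$, so $\mathbf c$ lies on a null geodesic. Coordinates $\mathbf x$ transverse to this geodesic and vanishing on it satisfy $|\Delta\mathbf x|\le C(|\mathbf x|+|\nabla\mathbf x|)$ along $\Phi$. By unique continuation the whole image of $\Phi$ lies on the geodesic, unless it is a point.

By Lemma \ref{conf}(i), whose proof applies equally to the limiting wedge in Minkowski space, $\varrho\ge c$ on the image, and the image has diameter at most $C$. So the radius of our ball is infinite. As $|\nabla z|\le1/\lambda_i$, Step 1 follows.

In particular, for each fixed $R$ and large $i$,
\begin{equation}\label{bounds}
c\le\int_{B_1}P^4,\qquad\int_{B_R}P^4\le C,\qquad|\Ric_G|\le C\min(1,P^2)\ \text{ on }B_R,
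\end{equation}
with constants independent of $R$.

\emph{Step 2: volume growth.} We use the Petersen--Wei argument \cite{PW} near its critical exponent, as in Carron \cite{Ca}. Let $\rho$ be the distance from $y_i$. Let $\mathcal J$ be the volume density in polar coordinates, extended by zero beyond the cut locus, and let $h=(\mathcal J'/3\mathcal J)_+$. Where $h>0$ we have $h'+h^2\le|\Ric_G|/3$. For $0<\epsilon\le1$ it follows that
\[
(h^{3+\epsilon}\mathcal J)'\le\big(2|\Ric_G|\,h^{2+\epsilon}-\epsilon h^{4+\epsilon}\big)\mathcal J\le C\epsilon^{-1}|\Ric_G|^2\mathcal J .
\]
By \eqref{bounds}, $\int_{\partial B_\rho}h^{3+\epsilon}\le C/\epsilon$ for $\rho\ge1$. H\"older's inequality then bounds the derivative of $|\partial B_\rho|^{1/(3+\epsilon)}$ above by $(C/\epsilon)^{1/(3+\epsilon)}$. So $|\partial B_\rho|\le C\rho^{3+\epsilon}/\epsilon$. On the annulus $\mathcal A_l=B_{2^{l+1}}\setminus B_{2^l}$ take $\epsilon=1/l$. A second use of H\"older's inequality gives
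\begin{equation}\label{vol}
\int_{\mathcal A_l}\big(2^{-4l}+2^{-2l}h^2\big)\le Cl .
\end{equation}

\emph{Step 3.} Let $\eta$ be a standard nonincreasing cutoff function of $\rho$ that passes from $1$ to $0$ on $\mathcal A_l$. Since $\Delta\rho\le3h$ weakly, we can use $\Theta=C(2^{-2l}+2^{-l}h)1_{\mathcal A_l}$ in \eqref{cacc}. The last term of \eqref{cacc} acquires the factor $\lambda_i^{-4}$ under our scaling. By \eqref{bounds} and \eqref{vol},
\[
c\le C\Big(l\int_{\mathcal A_l}P^4\Big)^{1/2}+o(1)\qquad(i\to\infty).
\]
Thus $\liminf_i\int_{\mathcal A_l}P^4\ge c/l$ for every $l$. The harmonic series diverges, which contradicts \eqref{bounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(d)}]
By Theorem \ref{point} and Lemma \ref{local}, the $G_j$ have bounded tilt and bounded geometry at scale $\varrho$. Their areas are locally bounded. So in $\mathcal D^\circ$ the set $\overline\Sigma$, which we now call $\Sigma$, is locally a finite union of smooth extremal sheets with the same bounds. The projections of these sheets do not cross.

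We use the minimality of $E$ from (a) by comparison with symmetric differences $E\,\triangle\,O$. Suppose that two sheets come within $\epsilon^2\varrho$ of each other. They then stay within $C\epsilon^2\varrho$ over a disc of radius $\epsilon\varrho$. Taking for $O$ the region between them saves area $c(\epsilon\varrho)^{n-1}$ at a cost of $C\epsilon(\epsilon\varrho)^{n-1}$. Hence the sheets are separated by $c\varrho$, and $\Sigma\setminus\Gamma$ is embedded.

It remains to study $\Gamma$. As in the boundary regularity theory of Hardt and Simon \cite{HS}, and in \cite[\S4]{E}, we show that blow-ups are single half-planes. Near $b\in\Gamma$ use coordinates $(x,h,r,\hat t)$, where $x\in\Gamma$ and $h$ is signed distance to $\Gamma$ in $S$. By Lemma \ref{wedge}, $\vartheta=(h/r,\hat t/r)$ is bounded on $\Sigma$, and $|\hat t|\le(1-c_0)r$. Rescalings of $\Sigma$ about points of $\Gamma$ subconverge in $\{r>0\}$, smoothly and with multiplicity one, to extremal submanifolds of Minkowski space. These blow-ups are nonempty, because $\Sigma$ separates the two sides of the wedge. A \emph{half-plane} will mean a set $\{\vartheta=\text{const},\ r>0\}$.

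\emph{No blow-up contains two half-planes.} Suppose that one does, and let $\eta_1,\eta_2$ be their unit conormals. Their sum lies in the wedge and so is spacelike. Their difference is not timelike, by achronality. Hence $0\le|\eta_1-\eta_2|^2=4-|\eta_1+\eta_2|^2<4$. Let $O$ be the projection of
\[
\{|x|<L\}\times\{a_1\eta_1+a_2\eta_2:\ a_1,a_2>0,\ \delta<a_1+a_2<1\}.
\]
Let $v_L$ be the volume of $\{|x|<L\}$. The two faces of $O$ on the half-planes have total area $2(1-\delta)v_L$. In an achronal graph containing both half-planes, Jensen's inequality along each chord shows that the faces $a_1+a_2\in\{\delta,1\}$ lift with total area at most $(1+\delta)|\eta_1-\eta_2|v_L$. The remaining faces have area $O(v_L/L)$. Take $\delta$ small and $L$ large. Then the corresponding modification of $E$, at a small scale, decreases $\Per_M$. This is impossible.

\emph{The function $\vartheta$ has a limit at $b$.} We use Krylov's barrier argument. Suppose that the compact set of limit values has more than one point, and let $\vartheta_0,\vartheta_1$ realize its diameter. Fix a blow-up centered at $b$. The function
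\[
\psi=r\,(\vartheta_0-\vartheta_1)\cdot(\vartheta_0-\vartheta)
\]
is linear in the coordinates. On the blow-up it is harmonic and nonnegative, and it vanishes only where $\vartheta=\vartheta_0$. If it has a zero, the maximum principle shows that the blow-up contains the half-plane $\{\vartheta=\vartheta_0\}$.

Suppose that it has no zero, and work on the rescaled surfaces in $\{|x|\le2,\ r\le\delta\}$. There $\psi\ge-o(1)r$ and $\Delta\psi=o(1)$, and $\psi\ge\kappa>0$ where $r=\delta$. For $|x_0|\le1$ put
\[
\Psi=r+(r^2+h^2+\hat t^2)-3\delta|x-x_0|^2 .
\]
Each tangent space contains a unit vector annihilated by $dx$, so $\Delta(r^2+h^2+\hat t^2)\ge2-o(1)$. For small $\delta$ it follows that $\Delta\Psi\ge1$ and $\Psi\le2\delta$, and that $\Psi\le-\delta$ where $|x-x_0|=1$. By the maximum principle, $\psi\ge\kappa\Psi/(2\delta)$ on $\{|x-x_0|\le1,\ r\le\delta\}$. Hence $\psi\ge\kappa r/(2\delta)$ near $b$. This is absurd, because $\vartheta_0$ is a limit value.

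So the blow-up contains $\{\vartheta=\vartheta_0\}$. By symmetry it also contains $\{\vartheta=\vartheta_1\}$, which we have excluded.

Thus $\vartheta$ extends continuously to $\Gamma$. Every blow-up, also with moving centers, is therefore one half-plane of multiplicity one. So near $\Gamma$ the surface $\Sigma$ is a uniformly spacelike graph over the $(x,r)$ half-space, with bounded gradient and with second derivatives $O(1/r)$. It solves a system of the form \eqref{coord} with zero boundary values. The last step in the proof of Theorem \ref{dirichlet} shows that it is smooth up to $\Gamma$.
\end{proof}

\end{document}
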